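# Quantum connections of Fano GIT quotients are of geometric origin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano manifold obtained as a free GIT quotient of an affine local complete intersection by a reductive group, with unstable locus of codimension at least two. We prove that the regularized quantum connection of $X$ is of geometric origin, as mirror symmetry predicts. The group may be nonabelian, no convexity is assumed, and the result covers the whole cohomology of $X$. In every genus, the regularized descendant series of $X$ are integrals of rational functions. The proofs rest on an operator-valued $I$-function, obtained by localization on a graph space in which the target is resolved over one point of the domain.

## 1. Introduction

This section fixes the setting and states the results. We follow [CKM, Z] for the foundations of quasimap theory.

### 1.1. Overview

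Mirror symmetry predicts that the quantum connection of a Fano manifold becomes a piece of a Gauss–Manin connection after a Laplace transform [KKP, CCGGK].

For a GIT quotient $X=W/\!/G$, Zhou's wall-crossing theorem [Z] relates the Gromov–Witten theory of $X$ to the quasimap $I$-function. Two problems separate this from the prediction. First, the $I$-function computes only part of the quantum connection. For a hypersurface it misses the primitive cohomology. Second, it does not come with a family of varieties. We solve both problems.

#### 1.1.1. Motivations and applications

Geometric origin is a strong global restriction. By [De], each irreducible factor of such a connection is a summand of the Gauss–Manin connection of a smooth projective family. Its monodromy therefore preserves a nondegenerate Hermitian form and has algebraic integer traces.

Quantum multiplication on non-ambient classes also enters the irrationality criteria of [CKK], where it is determined by special arguments for each type of target. Theorem 1.4.1 gives one formula for all semi-positive quotients.

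#### 1.1.2. Relation to others' work

The prediction has been proven in several forms.

1. It holds for the ambient cohomology of nef toric complete intersections [Gi1, Ir, RS].
2. It holds for flag varieties [LT, Cho].
3. For the quantum period, it is known for Fano threefolds [CCGGK, CCGK] and in the presence of suitable anticanonical boundaries [Jo].

Mirrors for other nonabelian quotients are studied in [Ka, GGW]. The closest formulas to ours are Webb's [We], which compute the ordinary $I$-function of a nonabelian quotient. Exponential type, a local consequence of geometric origin, is proven by symplectic methods in [PS, Che].

#### 1.1.3. Summary of the results

We prove a mirror formula for the whole cohomology (Theorem 1.4.1). In the Fano case we deduce geometric origin (Theorem 1.5.1) and integral formulas in all genera (Theorem 1.5.2). Theorem 1.6.1 is a weaker statement for Calabi–Yau quotients.

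This falls short of the full mirror conjecture. We do not treat arbitrary Fano manifolds. Our families are in general larger than the expected mirrors, and we do not produce a Laurent polynomial or compare Hodge filtrations and integral structures.

### 1.2. The target space

We work over $\mathbb C$. Let a reductive group $G$ act on an affine variety $W$ with local complete intersection singularities, and let $\theta$ be a character. We assume that

- the invariant functions on $W$ are constant;
- $W^{\mathrm{ss}}(\theta)=W^{\mathrm s}(\theta)$ is smooth and nonempty, and $G$ acts freely on it.

Then $X=W^{\mathrm{ss}}/G$ is a smooth projective variety, open in $\mathfrak X=[W/G]$. Let $H=H^*(X,\mathbb Q)$, with Poincaré pairing $(\ ,\ )$.

The class of a quasimap is a homomorphism $\beta:\operatorname{Pic}\mathfrak X\to\mathbb Z$. We write $\beta\ge0$ for such classes, $\beta>0$ for the nonzero ones, and $\Lambda$ for the Novikov ring. A Gromov–Witten invariant of class $\beta$ is the sum over the homology classes inducing $\beta$. Set
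$$\kappa(\beta)=\beta(\det\mathbb T_{\mathfrak X}).$$
We give $q^\beta$ degree $\kappa(\beta)$, the variable $z$ degree $1$, and $H^k$ degree $k/2$.

**Definition 1.2.1.** The presentation $X\subset\mathfrak X$ is

- *semi-positive* if $\kappa(\beta)\ge0$ for all $\beta>0$;
- *Fano* if $X$ is Fano and $\kappa(\beta)>0$ for all $\beta>0$;
- *Calabi–Yau* if $\kappa(\beta)=0$ for all $\beta>0$.

If the unstable locus has codimension at least two, the presentation is Fano whenever $X$ is Fano, and Calabi–Yau whenever $K_X$ is torsion (Lemma 2.1.2).

### 1.3. Periods and geometric origin

**Definition 1.3.1.** An element of $\Lambda$ is a *period series* if it is the $q$-expansion of
$$\frac1{(2\pi i)^a}\int_{[0,1]^b\times(S^1)^a}\frac{f(q,u,y)}{h(q,u,y)}\,du_1\cdots du_b\,\frac{dy_1\cdots dy_a}{y_1\cdots y_a}.\tag{1.1}$$
Here $f,h$ are finite combinations of the $q^\beta$, $\beta\ge 0$, with coefficients in $\mathbb Q[u,y^{\pm1}]$, and the coefficient of $q^0$ in $h$ is $1$.

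Period series form a $\mathbb Q$-algebra. For a semi-positive presentation, the *regularization* of $\sum a_\beta q^\beta$ is $\sum\kappa(\beta)!\,a_\beta q^\beta$.

**Definition 1.3.2.** A connection over $\mathbb C(s)$ is *of geometric origin* if it is a subquotient of a finite sum of Gauss–Manin connections $H^m(U_s,D_s)$. Here $U$ is smooth over a dense open subset of the $s$-line, and $D\subset U$ is a relative simple normal crossing divisor.

### 1.4. The mirror formula

For $\tau\in H^{\mathrm{even}}\otimes\Lambda$ with no $q^0$ term, define $L_\tau(z)$ by
$$(L_\tau(z)a,b)=(a,b)+\sum_{\beta,k}\frac{q^\beta}{k!}\Big\langle a,\frac b{z-\psi},\tau,\dots,\tau\Big\rangle_{0,2+k,\beta},\tag{1.2}$$
omitting unstable terms. For a semi-positive presentation, homogeneity shows that the small $I$-function of [Z] has the form $I_0+I_1/z+O(z^{-2})$. The *mirror map* is $\tau=I_1/I_0$.

In Section 3 we construct a series $\mathbb I(q,z)$ with coefficients in $\operatorname{End}(H)[z^{\pm1}]$. Formula (3.1) expresses it as a sum over cocharacters.

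**Theorem 1.4.1.** *For a semi-positive presentation with mirror map $\tau$, we have*
$$\mathbb I(q,z)=L_\tau(z)\,P(q,z),\qquad P=\mathrm{id}+\sum_{\beta>0}q^\beta P_\beta,\quad P_\beta\in\operatorname{End}(H)[z].$$
*This factorization determines $L_\tau$ from $\mathbb I$.*

### 1.5. The Fano case

Let $K$ be small quantum multiplication by $c_1=c_1(X)$ at $q=1$. Let $\nu$ act on $H^k$ by the positive integer $\dim X+1-\lfloor k/2\rfloor$. The *regularized quantum connection* on $H\otimes\mathbb C(s)$ is
$$\widehat\nabla=d+\nu\,(K-s)^{-1}ds .$$
It is a Laplace transform of the quantum connection, in the form introduced by Dubrovin [Du]. We recall the relation in Section 4.3.

**Theorem 1.5.1.** *For a Fano presentation, $\widehat\nabla$ is of geometric origin. The families can be defined over $\mathbb Q$.*

**Theorem 1.5.2.** *Consider a Fano presentation. Let $2g-2+n>0$, $\gamma_i\in H$ and $w_i\in\mathbb Q^*$. Then*
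$$\sum_{\beta\ge0}\kappa(\beta)!\,q^\beta\Big\langle\frac{\gamma_1}{w_1-\psi_1},\dots,\frac{\gamma_n}{w_n-\psi_n}\Big\rangle_{g,n,\beta}$$
*is a period series. So are the regularized matrix entries of $L_0(1)$, which include the regularized quantum period.*

### 1.6. The Calabi–Yau case

**Theorem 1.6.1.** *For a Calabi–Yau presentation, the components of the mirror map $\tau$ and the matrix entries of $L_\tau(1)$ are quotients of period series.*

### 1.7. Idea of the proof

We adapt the graph space argument of Givental and of Ciocan-Fontanine–Kim [CK]. A quasimap from $\mathbb P^1$ sends $0$ into $\mathfrak X$, so only classes that extend to $\mathfrak X$ can be inserted there. The new step is to resolve the rational map $\mathfrak X\dashrightarrow X$ and to record a lift of the image of $0$ to the resolution. Every class on $X$ can then be inserted. The obstruction theory remains perfect even when $W$ is singular, because a quasimap meets the singular locus at only finitely many points.

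The fixed loci are indexed by cocharacters. They and their virtual classes are constant along the faces of a finite hyperplane arrangement. Within a face, only the weights of the normal bundle vary, and these contribute factorials and harmonic sums. Multiplication by $\kappa(\beta)!$ balances the factorials. Each term is then an integral of powers of fixed Laurent polynomial matrices, and the sum over the face is a geometric series.

## 2. The resolved graph space

### 2.1. Equations for the target

**Lemma 2.1.1.** *The stack $\mathfrak X$ has a presentation $[W'/G']$, with $G'$ reductive, such that*

1. *$W'$ is closed in a representation $V$, and $0$ is its only closed orbit;*
2. *near $W'$, it is the zero scheme of an equivariant regular section $V\to E$, for a representation $E$.*

*Every line bundle on $\mathfrak X$ comes from a character of $G'$.*

*Proof.* Since the invariants are constant, $W$ has a unique closed orbit. The stabilizer $G'$ of a point on it is reductive. As the affine quotient is a point, Luna's slice theorem [Lu] gives $W\cong G\times^{G'}W'$, where $W'$ is affine and its only closed orbit is a fixed point. Embed $W'$ equivariantly in a representation $V$, with that point at $0$.

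Let $I\subset\mathfrak m$ be the ideals of $W'$ and $0$. Choose a subrepresentation $E^\vee\subset I$ that maps isomorphically to $I/\mathfrak mI$. Since $W'$ is a local complete intersection, a basis of $E^\vee$ is a regular sequence generating $I$ near $0$. This condition holds on an invariant open subset of $W'$ containing $0$. Every orbit closure contains $0$, so that subset is $W'$.

Twist a given line bundle by a character so that $G'$ acts trivially on its fiber at $0$. By reductivity it has an invariant section that is nonzero at $0$. The same argument shows that this section vanishes nowhere. ∎

Quasimap theory depends only on $X\subset\mathfrak X$ and the polarization. From now on $(W,G)$ denotes this new presentation, and $W^{\mathrm{ss}}$ is the preimage of $X$. The group may be disconnected. We have
$$\mathbb T_{\mathfrak X}=[\mathfrak g\to V\to E]\quad\text{in degrees }-1,0,1.$$

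**Lemma 2.1.2.** *Suppose that $W\setminus W^{\mathrm{ss}}$ has codimension at least two. The presentation is Fano if $X$ is Fano, and Calabi–Yau if $K_X$ is torsion.*

*Proof.* Let $\mathcal L$ be a line bundle on $\mathfrak X$ that is semiample on $X$. Since $W$ is Cohen–Macaulay, sections of its powers extend from $X$ to $\mathfrak X$. On each component of a quasimap, some such section is not identically zero. Hence $\beta(\mathcal L)\ge0$ for $\beta\ge0$.

If $K_X$ is torsion, apply this to $(\det\mathbb T_{\mathfrak X})^{\pm1}$. If $X$ is Fano, apply it to $(\det\mathbb T_{\mathfrak X})^{m}\otimes\mathcal L_\theta^{-1}$ for $m\gg0$, where $\mathcal L_\theta$ is the polarization. The claim follows because $\beta(\mathcal L_\theta)>0$ for $\beta>0$ [CKM]. ∎

### 2.2. The definition of the space

Let $Y$ be an equivariant projective resolution of the closure, in $W\times X$, of the graph of $W^{\mathrm{ss}}\to X$. We choose it to be an isomorphism over $W^{\mathrm{ss}}$. The smooth stack $\mathfrak Y=[Y/G]$ has morphisms
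$$\mathfrak X\longleftarrow\mathfrak Y\longrightarrow X.$$
The first is projective, and both restrict to the identity on the open substack $X$.

Let $\mathfrak C$ be the stack of curves consisting of a parametrized $\mathbb P^1$ and a chain of rational curves attached at $\infty$, with a marking on the last component. The chain may be empty, in which case the marking is $\infty$. This stack is open in the fiber over $\infty$ of the evaluation map on one-pointed prestable genus-zero maps of degree one to $\mathbb P^1$. It is smooth of dimension zero.

Let $Q_\beta$ parametrize quasimaps of class $\beta$ from these curves, with positive degree on every component of the chain. It is closed in the one-pointed $0^+$-stable graph space, so it is a proper Deligne–Mumford stack [CKM]. The point $0\in\mathbb P^1$ is always a smooth point of the curve, and evaluation there gives $Q_\beta\to\mathfrak X$.

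**Definition 2.2.1.** The *resolved graph space* is
$$M_\beta=Q_\beta\times_{\mathfrak X}\mathfrak Y.$$
Let $\mathrm{ev}_0$ be the composition $M_\beta\to\mathfrak Y\to X$, and let $\mathrm{ev}_\infty:M_\beta\to X$ be evaluation at the marking.

This is again a proper Deligne–Mumford stack. Rotation of $\mathbb P^1$ gives a $\mathbb C^*$-action on it, for which both evaluation maps are invariant. Let $z$ be the equivariant first Chern class of $T_0\mathbb P^1$.

### 2.3. The virtual fundamental class

Write $\pi$ for the universal curve and $u$ for the universal quasimap.

**Lemma 2.3.1.** *The stack $M_\beta$ has an equivariant perfect obstruction theory whose virtual tangent complex has class*
$$\mathbb T_{\mathfrak C}+R\pi_*\big(u^*\mathbb T_{\mathfrak X}(-0)\big)+\mathbb T_{\mathfrak Y}.\tag{2.1}$$
*Its virtual dimension is $\dim X+\kappa(\beta)$.*

*Proof.* Give $Q_\beta$ the structure of an open substack of the derived mapping stack over $\mathfrak C$, and take the derived fiber product with $\mathfrak Y$. The relative tangent complex of $Q_\beta\to\mathfrak C\times\mathfrak X$ is the middle term of (2.1). By base change, the same holds for $M_\beta\to\mathfrak C\times\mathfrak Y$.

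For a quasimap $u:C\to\mathfrak X$, the complex $u^*\mathbb T_{\mathfrak X}$ lies in degrees at most $1$. Its cohomology sheaf in degree $1$ is supported at the finitely many base points. Thus
$$\mathbb H^i\big(C,u^*\mathbb T_{\mathfrak X}(-0)\big)=0\qquad(i\ge2).$$
Since $\mathfrak C\times\mathfrak Y$ is smooth, the derived stack $M_\beta$ is quasi-smooth. Its cotangent complex gives the obstruction theory [STV]. The dimension follows from Riemann–Roch. ∎

## 3. Localization on the resolved graph space

Let $F_\beta\subset M_\beta$ be the part of the fixed locus on which the domain is irreducible. We define
$$\mathbb I(q,z)\,a=\sum_{\beta\ge0}q^\beta\,\mathrm{ev}_{\infty*}\left(\frac{\mathrm{ev}_0^*a\cap[F_\beta]^{\mathrm{vir}}}{e_{\mathbb C^*}(N^{\mathrm{vir}})}\right),\qquad a\in H.$$
Its constant term is the identity, because $M_0=X$. By Lemma 2.3.1, it is homogeneous of degree zero.

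### 3.1. The fixed loci with irreducible domain

Let $T\subset G$ be a maximal torus with cocharacter lattice $N$. Choose a faithful representation of $G$, and a $T$-equivariant locally closed embedding $Y\subset\mathbb P(U)$. Consider the arrangement in $N_{\mathbb R}$ defined by

- the weights of $V$, $E$ and $\mathfrak g$;
- the differences of weights of the faithful representation;
- the differences of weights of $U$.

A *face* $\sigma$ is one of the finitely many relatively open cones of this arrangement. For $\lambda\in\sigma\cap N$, the following objects depend only on $\sigma$:

- the centralizer $G_\sigma$ of $\lambda$, and the subgroup $P_\sigma$ of elements $g$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists;
- the subscheme $W_\sigma\subset W$ on which $\lim_{t\to0}\lambda(t)w$ exists;
- the fixed subschemes $W^\sigma$ and $Y^\sigma$;
- the limit maps $P_\sigma\to G_\sigma$ and $W_\sigma\to W^\sigma$;
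- the number $n_\sigma$ of cocharacters of $T$ conjugate to $\lambda$.

Set
$$F_\sigma=\big((W_\sigma\cap W^{\mathrm{ss}})\times_{W^\sigma}Y^\sigma\big)/P_\sigma,$$
where $P_\sigma$ acts on $Y^\sigma$ through $G_\sigma$. This scheme is projective over the flag bundle $W^{\mathrm{ss}}/P_\sigma\to X$, and hence is projective. By Lemma 2.1.1, pairing characters with $\lambda$ defines a class $\beta(\lambda)$ that is linear in $\lambda$.

**Lemma 3.1.1.** *The locus $F_\beta$ is the disjoint union, over conjugacy classes of $\lambda$ with $\beta(\lambda)=\beta$, of the schemes $F_\sigma$ with $\lambda\in\sigma$.*

*Proof.* A quasimap from the parametrized $\mathbb P^1$ has no automorphisms, since it sends a dense open subset to the scheme $X$. A fixed family therefore has a unique equivariant structure. On $\mathbb P^1\setminus\{0\}$ it has no base points and is constant along the curve. So fixed families are the same as families of maps $[\mathbb A^1/\mathbb G_m]\to\mathfrak X$ that send $1$ into $X$.

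The stack of all maps $[\mathbb A^1/\mathbb G_m]\to[W/G]$ is the union of the $[W_\sigma/P_\sigma]$ over conjugacy classes of $\lambda$ [HL, §1.4]. Evaluation at $1$ is induced by inclusion, and evaluation at $0$ by the limit map. A point $w$ corresponds to the quasimap $t\mapsto\lambda(t)w$, of class $\beta(\lambda)$.

The group $\mathbb C^*$ acts through $\lambda$ on the fiber of $Y\to W$ over the limit point. Taking fixed points gives $F_\sigma$. ∎

Call $\sigma$ *effective* if $W_\sigma\cap W^{\mathrm{ss}}\neq\emptyset$.

**Lemma 3.1.2.** *If $\sigma$ is effective and $0\ne\lambda\in\overline\sigma\cap N$, then $\beta(\lambda)>0$. In particular, $\overline\sigma$ contains no line.*

*Proof.* Take $w\in W_\sigma\cap W^{\mathrm{ss}}$. Weights that are nonnegative on $\sigma$ are nonnegative on $\lambda$, so $t\mapsto\lambda(t)w$ defines a quasimap. Its value at $0$ is fixed by $\lambda$. Since $G$ acts freely on $W^{\mathrm{ss}}$, the point $0$ is a base point. A quasimap with a base point has positive degree. ∎

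### 3.2. The virtual normal bundle

For a $K$-theory class $A$ with trivial action and an integer $j\ne0$, let
$$e_j(A)=(jz)^{\operatorname{rk}A}\exp\Big(\sum_{r\ge1}\frac{(-1)^{r-1}(r-1)!\operatorname{ch}_r(A)}{(jz)^r}\Big).$$
This is the Euler class of $A$ placed in weight $jz$. Put
$$\Pi_m(A)=\prod_{0<j<m}e_j(A)\quad(m>0),\qquad \Pi_m(A)=\prod_{m\le j<0}e_j(A)^{-1}\quad(m<0).$$

The cocharacters in $\sigma$ generate a central torus $T_\sigma\subset G_\sigma$. Decompose under its characters:
$$V-E-\mathfrak g=\sum_\chi A_\chi,\qquad T_Y|_{Y^\sigma}-\mathfrak g=\sum_\chi B_\chi.$$
We view $A_\chi$ and $B_\chi$ as classes on $F_\sigma$. Each nonzero $\chi$ that occurs has a constant, nonzero sign on $\sigma$, by the choice of arrangement.

**Proposition 3.2.1.** *The virtual class induced on $F_\sigma$ does not depend on $\lambda\in\sigma\cap N$, and*
$$\mathbb I(q,z)\,a=\sum_{\sigma\ \mathrm{effective}}\frac1{n_\sigma}\sum_{\lambda\in\sigma\cap N}q^{\beta(\lambda)}\,
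\mathrm{ev}_{\infty*}\left(\frac{\mathrm{ev}_0^*a\cap[F_\sigma]^{\mathrm{vir}}}{\prod_{\chi\ne0}\Pi_{\langle\chi,\lambda\rangle}(A_\chi)\,e_{\langle\chi,\lambda\rangle}(B_\chi)}\right).\tag{3.1}$$

*Proof.* Restrict (2.1) to the component indexed by $\lambda$. The first term vanishes. The filtration by $\lambda$-weights gives the equality of equivariant classes
$$u^*\mathbb T_{\mathfrak X}=\sum_\chi A_\chi\boxtimes\mathcal O_{\mathbb P^1}\big(\langle\chi,\lambda\rangle\cdot0\big).$$
The cohomology of $\mathcal O((m-1)\cdot0)$ is as follows.

- For $m>0$ it lies in degree $0$, with weights $0,z,\dots,(m-1)z$.
- For $m=0$ it vanishes.
- For $m<0$ it lies in degree $1$, with weights $mz,\dots,-z$.

In the third term of (2.1), $B_\chi$ has weight $\langle\chi,\lambda\rangle z$. Thus the Euler class of the moving part is the denominator in (3.1). The fixed part has class
$$B_0+\sum_{\chi>0\text{ on }\sigma}A_\chi,$$
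which is independent of $\lambda$. By Siebert's formula [Si], the virtual class of a projective scheme depends only on the scheme and the $K$-theory class of its obstruction theory. This proves the first claim, and Lemma 3.1.1 gives (3.1). ∎

**Example 3.2.2.** Let $X\subset\mathbb P^n$ be a smooth hypersurface of degree $d$, with hyperplane class $h$. Let $Y$ be the blowup of its cone at the vertex. For $\lambda=k>0$ we have $F_\sigma=X\times X$, and
$$\mathbb I\,a=a+\sum_{k\ge1}q^k\,\frac{\prod_{j=1}^{dk-1}(dh+jz)}{\prod_{j=1}^{k-1}(h+jz)^{n+1}}\sum_{i\ge0}\frac{\int_Xa\,h^i}{(h+kz)^{i+1}}.$$
For $a=1$ this is Givental's series. For primitive $a$ it equals $a$. When $d=n\ge4$, the mirror map is $d!\,q$, and Theorem 1.4.1 recovers the known formula $h\star a=-d!\,q\,a$ on primitive classes.

### 3.3. The localization relation

Define $S^{0^+}(z)$ using the $0^+$-stable quasimap invariants:
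$$(S^{0^+}(z)a,b)=(a,b)+\sum_{\beta>0}q^\beta\Big\langle\frac a{z-\psi},b\Big\rangle^{0^+}_{0,2,\beta}.$$

**Proposition 3.3.1.** *Each coefficient of $P(q,z):=S^{0^+}(-z)\,\mathbb I(q,z)$ is a polynomial in $z$.*

*Proof.* The fixed loci of $M_\beta$ with reducible domain are
$$F_{\beta-\beta'}\times_XQ^{0^+}_{0,2}(X,\beta'),\qquad\beta'>0.$$
The node at $\infty$ maps to the smooth variety $X$. As for the ordinary graph space [CK], the normalization sequence identifies the virtual class of this locus with the Gysin pullback of the product class along the diagonal of $X$. The moving part consists of the virtual normal bundle of $F_{\beta-\beta'}$ and the smoothing of that node. The latter has Euler class $-z-\psi$.

Virtual localization [GP, AKLPR] gives
$$\sum_\beta q^\beta\int_{[M_\beta]^{\mathrm{vir}}}\mathrm{ev}_0^*a\cup\mathrm{ev}_\infty^*b
=(\mathbb Ia,b)+\sum_{\beta'>0}q^{\beta'}\Big\langle\frac{\mathbb Ia}{-z-\psi},b\Big\rangle^{0^+}_{0,2,\beta'}=(Pa,b).$$
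Since $M_\beta$ is proper, each integral on the left lies in $\mathbb Q[z]$. ∎

## 4. The mirror formula and periods

From now on the presentation is semi-positive.

### 4.1. Wall-crossing

*Proof of Theorem 1.4.1.* Let $\mu(q,z)=[zI(q,z)-z]_+=(I_0-1)z+I_1$. By [Z, Corollary 1.11.3], the genus-zero descendant potentials satisfy
$$F_0^{0^+}(\mathbf t(z))=F_0^{\infty}\big(\mathbf t(z)+\mu(q,-z)\big)$$
up to constant and linear terms in $\mathbf t$. Take the quadratic part. The two-point $0^+$-series then equal the two-point Gromov–Witten series with any number of extra insertions $I_1+(1-I_0)\psi$. By the dilaton equation, summing over the insertions $(1-I_0)\psi$ replaces each $I_1$ by $I_1/I_0=\tau$.

Hence $S^{0^+}=S_\tau$, where $S_\tau$ is defined as in (1.2) but with the descendant at the first marking. The standard identity $L_\tau(z)S_\tau(-z)=\mathrm{id}$ [Gi2] and Proposition 3.3.1 give $\mathbb I=L_\tau P$.

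Write $L_\beta$ for the coefficient of $q^\beta$ in $L_\tau$. For $\beta>0$ it contains only negative powers of $z$, and
$$L_\beta+P_\beta=\mathbb I_\beta-\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1,\beta_2>0}}L_{\beta_1}P_{\beta_2}.\tag{4.1}$$
This determines both factors by induction on the degree. ∎

### 4.2. Summation over a face

We use the *moment functions* of Appendix A. Let $\mathcal E\subset\Lambda$ be the span of the series
$$\sum_{n\in\mathbb N^k}\frac{m(n)}{\kappa(\beta_n)!}\,q^{\beta_n},\qquad \beta_n=\beta_0+n_1\alpha_1+\dots+n_k\alpha_k,\tag{4.2}$$
where $k\ge0$, $m$ is a moment function, $\beta_0\ge0$ and $\alpha_i>0$.

Binomial coefficients are moment functions, so $\mathcal E$ is a ring. It contains every $q^\beta$, and it contains $\exp(cq^\beta)$ when $c\in\mathbb Q$ and $\kappa(\beta)=1$. It is preserved by $q^\beta\mapsto c^{\kappa(\beta)}q^\beta$. By Lemma A.3, the regularization of any element of $\mathcal E$ is a period series.

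**Proposition 4.2.1.** *The matrix entries of $\mathbb I(q,1)$ lie in $\mathcal E$.*

*Proof.* Fix an effective face $\sigma$ and a connected component of $F_\sigma$. Triangulating $\overline\sigma$ decomposes $\sigma\cap N$ into finitely many disjoint sets
$$\{\lambda=\lambda_0+n_1\lambda_1+\dots+n_k\lambda_k\mid n\in\mathbb N^k\},$$
with $\lambda_0\in\sigma$ and linearly independent $\lambda_1,\dots,\lambda_k\in\overline\sigma\cap N$. By Lemma 3.1.2, $\beta(\lambda)$ has the form required in (4.2).

Write $m_\chi=\langle\chi,\lambda\rangle$ and $a_\chi=\operatorname{rk}A_\chi$. For $\chi\neq0$, the function $|m_\chi|-1$ is affine in $n$ with coefficients in $\mathbb N$. By semi-positivity, so is
$$\kappa(\beta(\lambda))=\sum_\chi a_\chi m_\chi.\tag{4.3}$$

Let $H^{(r)}_m=\sum_{j=1}^mj^{-r}$. At $z=1$, for $m>0$ and $A$ of rank $a$, we have
$$\Pi_m(A)=\Big(\frac{m!}{m}\Big)^{a}\exp\Big(\sum_{r\ge1}(-1)^{r-1}(r-1)!\operatorname{ch}_r(A)\,H^{(r)}_{m-1}\Big),$$
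$$\Pi_{-m}(A)=\big((-1)^mm!\big)^{-a}\exp\Big(\sum_{r\ge1}(r-1)!\operatorname{ch}_r(A)\,H^{(r)}_{m}\Big).$$
The Chern characters are nilpotent, so these exponentials are finite sums. The class $e_{m_\chi}(B_\chi)^{-1}$ is a Laurent polynomial in $m_\chi$.

All the classes involved, including $[F_\sigma]^{\mathrm{vir}}$, are independent of $n$. By Lemma A.1, each matrix entry of the $\lambda$-term of (3.1) is therefore a moment function of $n$ times
$$\prod_{m_\chi>0}(m_\chi!)^{-a_\chi}\prod_{m_\chi<0}(|m_\chi|!)^{a_\chi}.$$
Multiply this product by $\kappa(\beta(\lambda))!$. By (4.3), the arguments of the factorials in the numerator and the denominator now have the same sum. The result is a moment function by Lemma A.2. ∎

### 4.3. The Fano case

**Proposition 4.3.1.** *For a Fano presentation, the matrix entries of $L_0(1)$ lie in $\mathcal E$.*

*Proof.* Let $\mathsf M$ be the monoid generated by the $\beta(\lambda)$, for $\lambda$ in the closures of the effective faces. It is finitely generated by Gordan's lemma. Since $\kappa$ is positive on its nonzero elements, only finitely many of them have $\kappa$ below a given bound. By (4.1), both $L_\tau$ and $P$ are supported on $\mathsf M$.

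The operator $P^{-1}$ is homogeneous of degree zero, and its coefficients are polynomial in $z$. Its coefficient of $q^\beta$ therefore vanishes when $\kappa(\beta)>\dim X$. Hence $P^{-1}$ is a polynomial in $q$.

Homogeneity also gives $\tau=c(q)\cdot1$, where $c(q)$ is a combination of the $q^\beta$ with $\kappa(\beta)=1$. This combination is finite, since $L_\tau(z)1=1+\tau/z+O(z^{-2})$ is supported on $\mathsf M$. The string equation gives $L_\tau=e^{c(q)/z}L_0$. Thus
$$L_0(1)=e^{-c(q)}\,\mathbb I(q,1)\,P(q,1)^{-1},$$
and all three factors have entries in $\mathcal E$. ∎

*Proof of Theorem 1.5.2.* The last assertion follows from Proposition 4.3.1. For $w\in\mathbb Q^*$, homogeneity expresses the entries of $L_0(w)$ through those of $L_0(1)$ with $q^\beta$ replaced by $w^{-\kappa(\beta)}q^\beta$. So they lie in $\mathcal E$, as do the entries of the adjoint operator $S_0(w)$.

Let $\bar\psi_i$ be the cotangent classes pulled back from $\overline{\mathcal M}_{g,n}$. The descendant–ancestor formula [KM, Gi2] states that
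$$\sum_\beta q^\beta\Big\langle\frac{\gamma_1}{w_1-\psi_1},\dots,\frac{\gamma_n}{w_n-\psi_n}\Big\rangle_{g,n,\beta}
=\sum_\beta q^\beta\Big\langle\frac{S_0(w_1)\gamma_1}{w_1-\bar\psi_1},\dots,\frac{S_0(w_n)\gamma_n}{w_n-\bar\psi_n}\Big\rangle_{g,n,\beta}.$$
Only finitely many monomials in the $\bar\psi_i$ are nonzero. The dimension constraint therefore bounds $\kappa(\beta)$ on the right. Since $X$ is Fano, only finitely many $\beta$ contribute there. The right side lies in $\mathcal E$, so its regularization is a period series. ∎

*Proof of Theorem 1.5.1.* Substitute $q^\beta=t^{\kappa(\beta)}$ in $L_0(1)$ and call the result $L(t)$. The quantum differential equation is
$$t\partial_t\big(t^{c_1}L(t)\big)=t^{c_1}L(t)\,(c_1\star_t),$$
and homogeneity gives $c_1\star_t=t\cdot t^{\nu}Kt^{-\nu}$. Hence the invertible matrix
$$\Psi(t)=t^{c_1}L(t)\,t^\nu=\sum_{d\ge1}t^{c_1+d}\,\Psi_d$$
satisfies $t\partial_t\Psi=\Psi\,(tK+\nu)$. With $\Psi_0=0$, this means
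$$(c_1+d)\Psi_d=\Psi_{d-1}K+\Psi_d\,\nu.\tag{4.4}$$

Put $p_d=(c_1+1)\cdots(c_1+d)$, with $p_0=1$, and define the formal Laplace transform
$$\widehat\Psi(s)=\sum_{d\ge1}p_{d-1}\,s^{-c_1-d}\,\Psi_d.$$
By (4.4),
$$\partial_s\widehat\Psi\cdot(K-s)=\sum_{d\ge1}p_{d-1}\,s^{-c_1-d}\big((c_1+d)\Psi_d-\Psi_{d-1}K\big)=\widehat\Psi\,\nu .$$
Thus $\widehat\Psi$ intertwines $\widehat\nabla$ with the trivial connection.

We check that $\widehat\Psi$ is invertible. Its rows solve a first-order linear system, so it suffices to show that they are independent over $\mathbb C$. Suppose $\ell\widehat\Psi=0$ for a constant covector $\ell$. Comparing powers of $s$ and $\log s$ gives $\ell\,c_1^jp_{d-1}\Psi_d=0$ for all $j,d$. The inverse of $p_{d-1}$ is a polynomial in the nilpotent operator $c_1$. Hence $\ell\,c_1^j\Psi_d=0$ for all $j,d$. This gives $\ell\Psi=0$, so $\ell=0$.

Next we compute the entries of $\widehat\Psi$. Take a basis vector on which $\nu$ acts by $b\ge1$. By Proposition 4.3.1, the corresponding entries of $L(t)$ are finite sums of series $\sum_n m(n)\,t^{k(n)}/k(n)!$, where $k(n)$ is affine with positive linear coefficients. Such a series contributes
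$$s^{-c_1}\sum_n m(n)\,\frac{p_{k(n)+b-1}}{k(n)!}\,s^{-k(n)-b}.$$
We have
$$\frac{p_{k+b-1}}{k!}=(k+1)\cdots(k+b-1)\,\exp\Big(\sum_{r\ge1}\frac{(-1)^{r-1}}r\,c_1^r\,H^{(r)}_{k+b-1}\Big),$$
and the entries of this matrix are moment functions of $k$. By Lemma A.3, each entry of $\widehat\Psi$ is a polynomial in $\log s$ whose coefficients are period series in $s^{-1}$. In particular, $\widehat\Psi$ converges for $|s|\gg0$.

Finally, consider an integral (1.1) in the variable $s^{-1}$, and set
$$U_s=\{h(s^{-1},u,y)\ne0\}\subset\mathbb A^b\times\mathbb G_m^a,\qquad D_s=\Big\{\prod_iu_i(1-u_i)=0\Big\}\cap U_s.$$
These pairs form a family over $\mathbb Q$. The integrand is a top-degree form, so it defines an algebraic section of $H^{a+b}(U_s,D_s)$. For $|s|\gg0$, the chain $[0,1]^b\times(S^1)^a$ lies in $U_s$ and defines a flat section of the dual. Likewise, $\log s$ is a period of the pair $(\mathbb G_m,\{1,s\})$.

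Taking products of pairs, we see that every entry of $\widehat\Psi$ is a finite sum of pairings of algebraic sections of Gauss–Manin connections with flat dual sections. Pairing with a flat section is a morphism of differential modules. So the differential module $\mathcal F$ generated by these entries is of geometric origin. Since $\widehat\Psi$ is invertible, it embeds $\widehat\nabla$ in $\mathcal F^{\oplus\dim H}$. ∎

### 4.4. The Calabi–Yau case

*Proof of Theorem 1.6.1.* Since $\kappa=0$, every element of $\mathcal E$ is a period series. All operators in Theorem 1.4.1 are homogeneous of degree zero. Therefore $L_\tau(1)-\mathrm{id}$ strictly raises cohomological degree, while $P(q,1)$ does not raise it.

So $\mathbb I(q,1)=L_\tau(1)P(q,1)$ is a block LU decomposition. Gaussian elimination expresses the entries of $L_\tau(1)$ as polynomials in the entries of $\mathbb I(q,1)$ and the inverses of its leading principal minors. These minors have constant term $1$. Proposition 4.2.1 now gives the claim for $L_\tau(1)$. The mirror map is the $H^2$-component of $L_\tau(1)1$. ∎

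## Appendix A. Moment functions

Representing binomial sums by constant terms is classical; see [BLS]. We also allow integration over cubes, as in [Ay], to include inverse binomial coefficients and harmonic sums.

Let $R=\mathbb Q[u_1,u_2,\dots,y_1^{\pm1},y_2^{\pm1},\dots]$. Let $\int:R\to\mathbb Q$ take the constant term in the $y_i$ and integrate each $u_i$ over $[0,1]$. A function $m:\mathbb N^k\to\mathbb Q$ is a *moment function* if
$$m(n)=\int\ell\,M_1^{n_1}\cdots M_k^{n_k}\,v$$
for commuting square matrices $M_i$, a row $\ell$ and a column $v$, all with entries in $R$.

**Lemma A.1.** *Moment functions are closed under sums, products, and composition with affine maps whose coefficients lie in $\mathbb N$. They include $c^n$ for $c\in\mathbb Q$, as well as*
$$n,\qquad\frac1{n+1},\qquad H_n^{(r)},\qquad\binom{a+b}a,\qquad\binom{a+b}a^{-1}.$$

*Proof.* For sums, take direct sums of matrices. For products, rename the variables so that the two sets are disjoint, and take tensor products. An affine substitution replaces the $M_i$ by monomials in them, and its constant term is absorbed into $v$.

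The function $c^n$ comes from a $1\times1$ matrix, as does $1/(n+1)=\int u_1^n$. Let $w=u_1\cdots u_r$. The upper right entry of $\begin{pmatrix}1&1\\0&w\end{pmatrix}^n$ is $1+w+\dots+w^{n-1}$, and its integral is $H^{(r)}_n$. The case $r=0$ gives $n$. Finally,
$$\binom{a+b}a=\int(1+y_1)^a(1+y_1^{-1})^b,\qquad\binom{a+b}a^{-1}=(a+b+1)\int u_1^a(1-u_1)^b.\qquad∎$$

**Lemma A.2.** *Let $a_i,b_j$ be affine functions on $\mathbb N^k$ with coefficients in $\mathbb N$ and $\sum a_i=\sum b_j$. Then $\prod a_i!/\prod b_j!$ is a moment function.*

*Proof.* It is the quotient of the multinomial coefficients of $(b_j)$ and $(a_i)$. Each multinomial coefficient is a product of binomial coefficients, so Lemma A.1 applies. ∎

**Lemma A.3.** *If $m$ is a moment function, $\beta_0\ge0$ and $\alpha_i>0$, then $\sum_n m(n)\,q^{\beta_0+\sum n_i\alpha_i}$ is a period series. The same holds with the effective monoid replaced by $\mathbb N$.*

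*Proof.* The series equals
$$\int q^{\beta_0}\,\ell\prod_i(1-q^{\alpha_i}M_i)^{-1}v.$$
By Cramer's rule the integrand is $f/h$ with $h=\prod_i\det(1-q^{\alpha_i}M_i)$. The coefficient of $q^0$ in $h$ is $1$. ∎

## References

[AKLPR] D. Aranha, A. Khan, A. Latyntsev, H. Park, C. Ravi, *Virtual localization revisited*, arXiv:2207.01652.

[Ay] J. Ayoub, *Une version relative de la conjecture des périodes de Kontsevich–Zagier*, Ann. of Math. 181 (2015).

[BLS] A. Bostan, P. Lairez, B. Salvy, *Multiple binomial sums*, J. Symbolic Comput. 80 (2017).

[CCGGK] T. Coates, A. Corti, S. Galkin, V. Golyshev, A. Kasprzyk, *Mirror symmetry and Fano manifolds*, European Congress of Mathematics (Kraków, 2012).

[CCGK] T. Coates, A. Corti, S. Galkin, A. Kasprzyk, *Quantum periods for 3-dimensional Fano manifolds*, Geom. Topol. 20 (2016).

[Che] Z. Chen, *On the exponential type conjecture*, preprint (2024).

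[Cho] C. H. Chow, *The $D_\hbar$-module mirror conjecture for flag varieties*, preprint (2023).

[CK] I. Ciocan-Fontanine, B. Kim, *Wall-crossing in genus zero quasimap theory and mirror maps*, Algebr. Geom. 1 (2014).

[CKK] L. Cavenaghi, L. Katzarkov, M. Kontsevich, *$9\frac12$ lectures in atom theory*, arXiv:2612.15096.

[CKM] I. Ciocan-Fontanine, B. Kim, D. Maulik, *Stable quasimaps to GIT quotients*, J. Geom. Phys. 75 (2014).

[De] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971), 44 (1974).

[Du] B. Dubrovin, *Geometry of 2D topological field theories*, Lecture Notes in Math. 1620 (1996).

[GGW] W. Gu, J. Guo, Y. Wen, *Nonabelian mirrors and Gromov–Witten invariants*, arXiv:2012.04664.

[Gi1] A. Givental, *A mirror theorem for toric complete intersections*, Progr. Math. 160 (1998).

[Gi2] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).

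[GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[HL] D. Halpern-Leistner, *On the structure of instability in moduli theory*, arXiv:1411.0627.

[Ir] H. Iritani, *Quantum cohomology and periods*, Ann. Inst. Fourier 61 (2011).

[Jo] S. Johnston, *Quantum periods, toric degenerations and intrinsic mirror symmetry*, preprint (2025).

[Ka] E. Kalashnikov, *Laurent polynomial mirrors for quiver flag zero loci*, Adv. Math. (2024).

[KKP] L. Katzarkov, M. Kontsevich, T. Pantev, *Hodge theoretic aspects of mirror symmetry*, Proc. Sympos. Pure Math. 78 (2008).

[KM] M. Kontsevich, Yu. Manin, *Relations between the correlators of the topological sigma-model coupled to gravity*, Comm. Math. Phys. 196 (1998).

[LT] T. Lam, N. Templier, *The mirror conjecture for minuscule flag varieties*, Duke Math. J. 173 (2024).

[Lu] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).

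[PS] D. Pomerleano, P. Seidel, *The quantum connection, Fourier–Laplace transform, and families of $A_\infty$-categories*, preprint (2023).

[RS] T. Reichelt, C. Sevenheck, *Non-affine Landau–Ginzburg models and intersection cohomology*, Ann. Sci. Éc. Norm. Supér. 50 (2017).

[Si] B. Siebert, *Virtual fundamental classes, global normal cones and Fulton's canonical classes*, in *Frobenius manifolds*, Vieweg (2004).

[STV] T. Schürg, B. Toën, G. Vezzosi, *Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes*, J. Reine Angew. Math. 702 (2015).

[We] R. Webb, *Abelianization and quantum Lefschetz for orbifold quasimap $I$-functions*, Adv. Math. (2024).

[Z] Y. Zhou, *Quasimap wall-crossing for GIT quotients*, Invent. Math. 227 (2022).
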